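\documentclass[11pt]{article}
\usepackage{amsmath, amssymb, amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{prob}[thm]{Problem}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\sgn}{\operatorname{sgn}}

\title{A Haefliger--Weber Theorem for $k$-Regular Maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $W_k(P)$ be the space of signed measures on $P$ with at most $k$ atoms and total variation at most one. Removal of singularities gives the following criterion.
\begin{thm}\label{main}
Let $P$ be a compact polyhedron of dimension $n\ge1$, let $k\ge 3$, and let $N\ge (k-1)(n+1)+2$. Then $P$ admits a $k$-regular map to $\R^N$ if and only if there is an odd map $W_k(P)\setminus\{0\}\to S^{N-1}$.
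\end{thm}
For odd $k$ such an odd map always exists, and the resulting bound is within one of the best possible. For a closed connected smooth manifold of dimension $n\ge k$ one can take $N=kn+1$. This is optimal when $k$ is even and $n$ is a power of two.
\end{abstract}

\section{Introduction}

\begin{defn}
A continuous map $f:P\to\R^N$ is {\em $k$-regular} if it takes every set of at most $k$ points to linearly independent vectors. The least $N$ for which such a map exists is denoted by $\nu_k(P)$.
\end{defn}

Equivalently, $\nu_k(P)$ is the least dimension of a space of continuous functions on $P$ in which arbitrary values can be interpolated at any $k$ points. The problem of finding this number goes back to Borsuk~\cite{Bo} and to Boltyanskii, Ryshkov and Shashkin, who obtained the general position bound.

\begin{thm}[\cite{BRS}]\label{brs}
If $P$ is a compact $n$-dimensional polyhedron, then $\nu_k(P)\le k(n+1)$.
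\end{thm}

The case $k=2$ is the embedding problem, where two classical results go beyond general position. Whitney's embedding theorem gives $\nu_2(M)\le 2n+1$ for a smooth $n$-manifold $M$. The Haefliger--Weber theorem~\cite{Hae,We} says that for $2m\ge 3n+3$ a compact $n$-polyhedron embeds in $\R^m$ as soon as its deleted product has an equivariant map to $S^{m-1}$.

For $k\ge3$ most of the known results are lower bounds that come from characteristic classes of configuration spaces~\cite{CH,Ch,Han,BLZ}. For Euclidean spaces there are also algebraic constructions, which give $\nu_k(\R^n)\le(k-1)(n+1)$~\cite{BJJM}. These constructions are local and do not apply to a general closed manifold or polyhedron.

\begin{prob}\label{prob}
Extend the theorems of Haefliger--Weber and Whitney to $k$-regular maps.
\end{prob}

Gromov~\cite[pp.~51--52]{Gr} asked for existence theorems of this type for conditions on several points. Harrison~\cite{Har} proved a Whitney-type theorem for one two-point condition, and listed $k$-regularity among the conditions for which the question is open.

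Theorem~\ref{main} solves the first part of Problem~\ref{prob} for every $k\ge3$. Its range extends $n-1$ dimensions below general position, about twice as far as the metastable range does for $k=2$. From it we deduce the following bounds, the second of which solves the other part of the problem for $n\ge k$.
\begin{itemize}
\item For odd $k$, the maximum of $\nu_k$ over compact $n$-polyhedra is $(k-1)(n+1)+1$ or $(k-1)(n+1)+2$ (Corollary~\ref{odd}).
\item Every closed connected smooth manifold of dimension $n\ge k$ has $\nu_k\le kn+1$. Equality is attained when $k$ is even and $n$ is a power of two (Corollaries~\ref{whitney} and~\ref{sharp}).
\end{itemize}

We follow the removal of singularities method of Gromov and Eliashberg~\cite{GE}, in which the coordinates of a formal solution are replaced by functions one at a time. It was applied to embeddings by Sz\H ucs~\cite{Sz}, and it is also the method of~\cite{Har}. In those papers the behaviour near the diagonal requires a separate analysis of jets. We avoid this by working with continuous semialgebraic functions and the weak topology on measures. In that topology the singular set can accumulate only at the zero measure.

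\section{Preliminaries}

\subsection{Semialgebraic sets}
We refer to~\cite{BCR} for the following facts. A set of negative dimension is understood to be empty.
\begin{itemize}
\item Semialgebraic maps do not raise dimension. A nonempty semialgebraic set $A$ satisfies $\dim(\overline A\setminus A)<\dim A$.
\item Compact semialgebraic pairs can be triangulated. Compact polyhedra are semialgebraic, and a closed smooth manifold is diffeomorphic to a semialgebraic submanifold of a Euclidean space.
\item A continuous semialgebraic function on a closed semialgebraic subset of a compact semialgebraic set has a continuous semialgebraic extension.
\item Let $A'\subset A$ be semialgebraic and let $h:A\to(0,\infty)$ be continuous and semialgebraic. Then for small $\delta>0$ the pair $(A,A')$ has a semialgebraic deformation retraction onto its part where $h\ge\delta$. This follows from Hardt's triviality theorem.
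\end{itemize}

\begin{prop}\label{gp}
Let $A$ be a semialgebraic set and $V$ a finite-dimensional vector space. Let $L_a:V\to\R^m$, $a\in A$, be a semialgebraic family of surjective affine maps. Then for almost all $v\in V$ the set $\{a\mid L_a(v)=0\}$ has dimension at most $\dim A-m$.
\end{prop}
\begin{proof}
The set $\{(a,v)\mid L_a(v)=0\}$ has dimension at most $\dim A+\dim V-m$. Hence the points of $V$ over which its fiber is nonempty and of dimension greater than $\dim A-m$ form a set of dimension less than $\dim V$.
\end{proof}

\subsection{Atomic measures}
From now on $P$ is a compact semialgebraic set of dimension $n\ge1$. For a measure $\ell=\sum c_i\delta_{x_i}$ with distinct atoms $x_i\in P$ we write
$$\|\ell\|=\sum|c_i|,\qquad \ell(f)=\sum c_if(x_i).$$
Let $W_k=W_k(P)$ be the set of measures with at most $k$ atoms and $\|\ell\|\le1$, with the weak topology. A map $f$ is $k$-regular exactly when $\ell(f)\ne0$ for all $\ell\in W_k\setminus\{0\}$.

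Let $V$ be the space of restrictions to $P$ of polynomials of degree at most $k(n+1)$. We fix an inner product on $V$ and write $|\cdot|$ for the Euclidean norms on $V$ and $V^*$. Elements of $V$ take arbitrary values at any $k(n+1)\ge 2k$ points. Thus $W_k$ is identified with a compact semialgebraic subset of $V^*$, the image of the map
\begin{equation}\label{param}
P^k\times\Big\{c\in\R^k\ \Big|\ \sum|c_i|\le1\Big\}\longrightarrow V^*,\qquad (x,c)\mapsto\sum c_i\delta_{x_i}.
\end{equation}
If $g$ is a continuous semialgebraic function on $P$, then $\ell\mapsto\ell(g)$ is a continuous semialgebraic function on $W_k$.

The map~\eqref{param} is closed, so over $W_k\setminus W_{k-1}$ it is a covering whose group is the symmetric group $\mathfrak S_k$. We put
$$X=\{\ell\in W_k\setminus W_{k-1}\mid \|\ell\|=1\},\qquad Y=X\cup W_{k-1}.$$
The set $Y$ is compact, being the union of $W_{k-1}$ and the image of $P^k\times\{\sum|c_i|=1\}$. Note that $\dim W_{k-1}\le(k-1)(n+1)$.

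Apply Hardt's theorem to the function $|\cdot|$ on $(W_k\setminus\{0\})/\pm1$ and lift the deformation to the double cover. For some $\delta>0$ this gives an odd semialgebraic retraction
$$r:W_k\setminus\{0\}\to K=\{\ell\in W_k\mid |\ell|\ge\delta\}.$$

\subsection{Separated measures}
Let $Z^\varepsilon\subset W_k$ consist of the measures with $\|\ell\|=1$ whose atoms of opposite signs are at distance at least $\varepsilon$. This compact semialgebraic set plays the role of the deleted product.

\begin{prop}\label{sep}
For all small $\varepsilon>0$ there is an odd map $W_k\setminus\{0\}\to Z^\varepsilon$.
\end{prop}
\begin{proof}
Consider the pairs $(\mu,\mu')$ of nonnegative measures such that $\|\mu\|+\|\mu'\|\le1$, the numbers of atoms of $\mu$ and $\mu'$ add up to at most $k$, and $\mu-\mu'\in K$. They form a compact semialgebraic set $\widetilde K\subset V^*\times V^*$, on which the transposition acts freely.

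The map $\widetilde K\to K$, $(\mu,\mu')\mapsto\mu-\mu'$, is equivariant and onto. Its fiber over $\ell$ is star-shaped about the Jordan decomposition $(\ell^+,\ell^-)$. By Smale's theorem~\cite{Sm}, a surjection of compact polyhedra with contractible and locally contractible fibers is a homotopy equivalence. The actions are free, so there is an equivariant map $K\to\widetilde K$. In view of the retraction $r$, it remains to map $\widetilde K$ equivariantly to $Z^\varepsilon$.

For $\ell=\mu-\mu'$ let $u\in V$ correspond to $\ell/|\ell|^2$ under the inner product, so that $\ell(u)=1$. With $t_+=\max\{t,0\}$, set
$$\kappa(\mu,\mu')=(u-\tfrac12)_+\,\mu-(-u-\tfrac12)_+\,\mu'.$$
Since $\mu(u)-\mu'(u)=1$ and the total mass is at most one, either $u\ge1$ at an atom of $\mu$ or $u\le-1$ at an atom of $\mu'$. Hence $\kappa\ne0$.

The functions $u$ have a common Lipschitz constant $C$, so atoms of $\kappa$ of opposite signs are at distance at least $1/C$. Both $\kappa$ and $\|\kappa\|$ depend continuously on $(\mu,\mu')$, and the transposition changes the sign of $\kappa$. Thus $\kappa/\|\kappa\|$ is the required map for $\varepsilon\le1/C$.
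\end{proof}

\subsection{Configuration spaces of graphs}
Let $M$ be a closed connected smooth $n$-manifold, $n\ge3$. Let $\Gamma$ and $\Lambda$ be graphs on the vertex set $\{1,\dots,s\}$, with loops and multiple edges allowed. We define
\begin{align*}
F_\Gamma&=\{x\in M^s\mid x_i\ne x_j\text{ for every edge }ij\text{ of }\Gamma\},\\
\Delta_\Lambda&=\{x\in F_\Gamma\mid x_i= x_j\text{ for some edge }ij\text{ of }\Lambda\}.
\end{align*}

\begin{prop}\label{graph}
If $\Gamma$ is connected, then $H^j(F_\Gamma,\Delta_\Lambda)=0$ for $j>(n-1)s+1$ and any local coefficients.
\end{prop}
\begin{proof}
We use deletion and contraction, with induction on $s$ and then on the number of edges. A loop in either graph makes the groups zero, and repeated edges can be dropped. We write $/e$ for the identification of the two ends of an edge $e$.

If $\Lambda$ has an edge $e$, the exact sequence of a triple and excision give
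$$H^{j-1}(F_{\Gamma/e},\Delta_{(\Lambda-e)/e})\to H^j(F_\Gamma,\Delta_\Lambda)\to H^j(F_\Gamma,\Delta_{\Lambda-e}).$$
The outer groups vanish by induction.

Suppose that $\Lambda$ has no edges and that $e$ lies on a cycle of $\Gamma$. Then $F_\Gamma$ is the complement in $F_{\Gamma-e}$ of the closed submanifold $F_{(\Gamma-e)/e}$ of codimension $n$. Since $n\ge3$, the coefficient system extends over $F_{\Gamma-e}$. In the Gysin sequence
$$H^j(F_{\Gamma-e})\to H^j(F_\Gamma)\to H^{j-n+1}(F_{(\Gamma-e)/e}),$$
where the last group is twisted by the normal orientation, the outer groups again vanish.

Finally, let $\Gamma$ be a tree. Forgetting leaves one at a time presents $F_\Gamma$ as a tower of $s-1$ bundles over $M$. Each fiber is $M\setminus\{pt\}$, which is homotopy equivalent to a complex of dimension at most $n-1$.
\end{proof}

\subsection{The Cohen--Handel obstruction}
Let $B_k(P)$ be the space of $k$-element subsets of $P$. Let $\xi_k$ be the vector bundle over it whose fiber over a subset consists of the measures supported there. A $k$-regular map to $\R^N$ embeds $\xi_k$ in the trivial bundle of rank $N$. This restricts the dual Stiefel--Whitney classes.

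\begin{prop}[\cite{CH}]\label{ch}
If $\bar w_j(\xi_k)\ne0$, then $\nu_k(P)\ge k+j$.
\end{prop}

For disjoint $A,A'\subset P$, the restriction of $\xi_{i+j}$ to $B_i(A)\times B_j(A')$ is $\xi_i\times\xi_j$. Hence the total class $\bar w$ is multiplicative on products of mod 2 cycles. Also $\bar w(\xi_2)=1+t+t^2+\cdots$, where $t=w_1(\xi_2)$.

We need two known cycles in $B_2(\RP^n)$ for $n=2^a\ge2$ (see~\cite{Han,Fe}).

(1) Let $H=\RP^{n-1}$ and let $\tau$ be the tangent bundle of $\RP^n$. Pairs of nearby points give a map of the projective bundle $\mathbb P(\tau|_H)$ to $B_2$ of a neighborhood of $H$. We have $t^{2n-2}[\mathbb P(\tau|_H)]=\bar w_{n-1}(\tau)[H]=1$.

(2) Let $C\subset B_2(\RP^n)$ be the $(2n-1)$-manifold of pairs of orthogonal lines. Over the Grassmannian $G_2(\R^{n+1})$ it is the projectivization of the bundle of traceless symmetric forms on the tautological plane. That bundle has total Stiefel--Whitney class $1+w_1$, so $t^2=tw_1$. Therefore $t^{2n-1}[C]=w_1^{2n-2}[G_2(\R^{n+1})]$. This is the parity of the Catalan number $\frac1n\binom{2n-2}{n-1}$, which is odd.

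\section{Main Result}

Let $\Sigma\subset X$. A {\em string} in $\Sigma$ is a sequence $\ell_1,\dots,\ell_m$ of distinct elements such that for every $i>1$ the support of $\ell_i$ meets the union of the preceding supports. We call $\Sigma$ {\em sparse} if every string has at most $n$ terms and each of these intersections is a single point. Subsets of sparse sets are sparse.

The first lemma is an interpolation statement. For $k=2$ it is related to the lifting of a map without triple points to an embedding (compare~\cite{Me}). Solving at points not used before is an idea familiar from the theory of linear superpositions~\cite{St}.

\begin{lemm}\label{interp}
Let $\Sigma\subset X$ be a sparse semialgebraic set such that $\Sigma\cup\{0\}$ is compact. Let $\psi$ be a continuous semialgebraic function on $\Sigma\cup\{0\}$ with $\psi(0)=0$. Then there is a continuous semialgebraic function $g$ on $P$ with $\ell(g)=\psi(\ell)$ for all $\ell\in\Sigma$.
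\end{lemm}
\begin{proof}
We use induction on $d=\dim\Sigma$, the case $\Sigma=\emptyset$ being trivial. There is $\gamma>0$ such that every coefficient of every $\ell\in\Sigma$ is at most $1-\gamma$ in absolute value. Otherwise a sequence in $\Sigma$ would converge to some $\pm\delta_x$, which is not in $\Sigma\cup\{0\}$.

First we solve the equations without regard to continuity. The relation ``the supports meet'' generates an equivalence relation on $\Sigma$. Each class has at most $n$ elements and can be ordered as a string. We take the lexicographically first such ordering $\ell_1,\dots,\ell_m$ with respect to coordinates in $V^*$.

Given numbers $e_1,\dots,e_m$, we define a function $u$ on the atoms of this class with $\ell_i(u)=e_i$ for all $i$. Write $c_x$ for the coefficient of $x$ in the measure being treated. On the atoms of $\ell_1$ put $u(x)=\sgn(c_x)e_1$. For $i>1$, the function $u$ is already defined at exactly one atom $y$ of $\ell_i$, and on the other atoms we put
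$$u(x)=\sgn(c_x)\,\frac{e_i-c_yu(y)}{1-|c_y|}.$$
Since $\|\ell_i\|=1$, this gives $\ell_i(u)=e_i$. Each value $u(x)$ is a linear combination of the $e_i$ with coefficients bounded by $\gamma^{-n}$.

Let $A\subset P$ be the union of the supports of all elements of $\Sigma$. Then $\dim A\le d$. Different classes have no atoms in common. Padding by zeros, we therefore obtain semialgebraic maps $\lambda_i:A\to\Sigma\cup\{0\}$ and bounded semialgebraic functions $a_i:A\to\R$, $i=1,\dots,n$, with the following property. For every function $e$ on $\Sigma\cup\{0\}$, the function
\begin{equation}\label{sol}
u(x)=\sum_{i=1}^n a_i(x)\,e(\lambda_i(x))
\end{equation}
satisfies $\ell(u)=e(\ell)$ for all $\ell\in\Sigma$.

Now we arrange continuity. Let $G\subset P\times(\Sigma\cup\{0\})^n\times\R^n$ be the graph of $(\lambda_1,\dots,\lambda_n,a_1,\dots,a_n)$. Its closure $\overline G$ is compact and projects onto $\overline A$. Let $B\subset P$ be the projection of $\overline G\setminus G$. Both $\overline G\setminus G$ and $B$ have dimension less than $d$, and hence so does the part $\overline G_B$ of $\overline G$ lying over $B$.

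Let $\Sigma'$ be the closure in $\Sigma$ of the set of nonzero measures that occur as coordinates of points of $\overline G_B$. Then $\dim\Sigma'<d$ and $\Sigma'\cup\{0\}$ is compact. By induction there is a continuous semialgebraic $g_0$ such that the continuous function
$$e(\ell)=\psi(\ell)-\ell(g_0)$$
vanishes on $\Sigma'\cup\{0\}$.

For this $e$, the expression $\sum a_ie(\lambda_i)$ is a continuous function on $\overline G$ that vanishes on $\overline G_B$. Over $\overline A\setminus B$ the projection $\overline G\to\overline A$ is one-to-one. So the function is constant on every fiber, and by compactness it descends to a continuous semialgebraic function $u$ on $\overline A$. On $A$ it is given by~\eqref{sol}. We extend $u$ to $P$ and take $g=g_0+u$.
\end{proof}

A {\em formal solution} is an odd continuous semialgebraic map $\varphi=(\varphi_1,\dots,\varphi_N):Y\to\R^N$ that vanishes only at $0$.

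For $1\le m\le n+1$ let $\Pi_{m,p}\subset X^m$ be the set of linearly independent $m$-tuples whose supports together contain exactly $p$ points. Such a tuple is described by $p$ points and $k-1$ free coefficients for each measure, so $\dim\Pi_{m,p}\le pn+m(k-1)$. We call $\varphi$ {\em generic} if the following hold for every $J\subset\{1,\dots,N\}$:
\begin{enumerate}
\item[(a)] the common zeros of the $\varphi_j$, $j\in J$, in $W_{k-1}\setminus\{0\}$ form a set of dimension at most $(k-1)(n+1)-|J|$;
\item[(b)] for all $m$ and $p$, the tuples in $\Pi_{m,p}$ that consist of common zeros of the $\varphi_j$, $j\in J$, form a set of dimension at most $pn+m(k-1)-m|J|$.
\end{enumerate}

\begin{lemm}\label{sparse}
Let $k\ge3$ and $N\ge(k-1)(n+1)+2$, and let $\varphi$ be a generic formal solution. For an index $i$ put
$$\Sigma=\{\ell\in Y\mid \varphi_i(\ell)>0,\ \varphi_j(\ell)=0\text{ for }j\ne i\}.$$
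Then $\Sigma$ is a sparse subset of $X$, and $\Sigma\cup\{0\}$ is compact.
\end{lemm}
\begin{proof}
The set $\Sigma\cup\{0\}$ is defined in $Y$ by $\varphi_i\ge0$ and $\varphi_j=0$ for $j\ne i$, so it is compact. By (a) with $|J|=N-1$, the set $\Sigma$ misses $W_{k-1}$.

Suppose that $\Sigma^m$ meets $\Pi_{m,p}$. By (b),
\begin{equation}\label{count}
0\le pn+m(k-1)-m(N-1)\le n\big(p-m(k-1)\big)-m.
\end{equation}
For a string we have $p\le m(k-1)+1$, with equality exactly when all the intersections are single points. So by~\eqref{count}, a linearly independent string with $m\le n+1$ terms has single-point intersections and satisfies $m\le n$.

We show by induction on $m$ that every string $\ell_1,\dots,\ell_m$ is linearly independent and has these two properties. This is clear for $m=1$. Assume it for $\ell_1,\dots,\ell_{m-1}$. Then $m\le n+1$, and it suffices to check that $\ell_m$ is not in the span of the preceding terms.

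It is not a multiple of one of them, because all terms have total variation one and $\Sigma\cap(-\Sigma)=\emptyset$. Consider a combination of $s\ge2$ of them with nonzero coefficients. Their supports cover at least $sk-(s-1)$ points, and at most $s-1$ of these points are covered more than once. Hence the combination has at least
$$sk-2(s-1)\ge 2k-2>k$$
atoms, and it cannot equal $\ell_m$.
\end{proof}

The next statement contains Theorem~\ref{main}.

\begin{thm}\label{thm}
Let $P$ be a compact semialgebraic set of dimension $n\ge1$, let $k\ge3$, and let $N\ge(k-1)(n+1)+2$. The following are equivalent:
\begin{enumerate}
\item[(i)] there is a $k$-regular map $P\to\R^N$;
\item[(ii)] for all small $\varepsilon>0$ there is an odd map $Z^\varepsilon\to S^{N-1}$;
\item[(iii)] there is an odd map $W_k\setminus\{0\}\to S^{N-1}$.
\end{enumerate}
\end{thm}
\begin{proof}
A $k$-regular map $f$ gives the odd map $\ell\mapsto\ell(f)/|\ell(f)|$, so (i) implies (ii). By Proposition~\ref{sep}, (ii) implies (iii).

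Assume (iii). On $K$ we approximate the given map by an odd polynomial map $q:V^*\to\R^N$ without zeros on $K$. Put $\varphi(\ell)=|\ell|\,q(r(\ell))$ and $\varphi(0)=0$. This is a formal solution, and $|\varphi(\ell)|\ge c|\ell|$ for some $c>0$.

We will use the following observation twice. Suppose that (a) and (b) hold for a set $J$ not containing $i$. Then for almost all $v\in V$ they hold for $J\cup\{i\}$ once $\varphi_i(\ell)$ is replaced by $\varphi_i(\ell)+\ell(v)$. Indeed, the map $v\mapsto\ell(v)$ is onto $\R$ for $\ell\ne0$. For a tuple in $\Pi_{m,p}$ the map $v\mapsto(\ell_1(v),\dots,\ell_m(v))$ is onto $\R^m$, since $p\le k(n+1)$. So Proposition~\ref{gp} applies.

Applying the observation with small $v$ for $i=1,\dots,N$ in turn, we make $\varphi$ a generic formal solution.

Now fix $i$, and let $\Sigma$ be as in Lemma~\ref{sparse}. By Lemma~\ref{interp} there is a continuous semialgebraic function $g$ with $\ell(g)=|\ell|$ on $\Sigma$. Let $f_i=g+v$, where $v\in V$ and $|v|<1$. Then $\ell(f_i)>0$ on $\Sigma$.

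The common zeros of the $\varphi_j$, $j\ne i$, in $Y\setminus\{0\}$ are exactly the points of $\Sigma\cup(-\Sigma)$. So replacing $\varphi_i$ by $\ell\mapsto\ell(f_i)$ gives a formal solution again. By the observation, it is generic for almost all $v$.

We do this for $i=1,\dots,N$. In the end $\varphi(\ell)=\ell(f)$, where $f=(f_1,\dots,f_N)$. Every nonzero measure with at most $k$ atoms is a multiple of an element of $Y\setminus\{0\}$. Hence $f$ is $k$-regular.
\end{proof}

\begin{cor}\label{odd}
Let $k\ge3$ be odd and $n\ge1$. Every compact $n$-dimensional polyhedron $P$ satisfies
$$\nu_k(P)\le(k-1)(n+1)+2,$$
and some such polyhedron satisfies $\nu_k(P)\ge(k-1)(n+1)+1$.
\end{cor}
\begin{proof}
For $\ell\in W_k\setminus W_{k-1}$ let $\sigma(\ell)=\pm1$ be the sign of the majority of its $k$ coefficients. This function is odd and locally constant. Hence $h(\ell)=\sigma(\ell)\operatorname{dist}(\ell,W_{k-1})$ extends by zero to an odd continuous function on $W_k$.

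By Theorem~\ref{brs} there is a $(k-1)$-regular map $f:P\to\R^{(k-1)(n+1)}$. The odd map $\ell\mapsto(\ell(f),h(\ell),0)$ has no zeros on $W_k\setminus\{0\}$, so Theorem~\ref{thm} gives the upper bound.

The lower bound is standard. Let $P_0$ be the $n$-skeleton of the $(2n+2)$-simplex. Van Kampen's obstruction~\cite{vK} says that $t^{2n}\ne0$ on $B_2(P_0)$. For the disjoint union $P$ of a point and $(k-1)/2$ copies of $P_0$ we get $\bar w_{(k-1)n}(\xi_k)\ne0$, and Proposition~\ref{ch} applies.
\end{proof}

For even $k$, the union of $k/2$ copies of $P_0$ shows in the same way that Theorem~\ref{brs} is sharp for polyhedra. For manifolds it can be improved.

\begin{cor}\label{whitney}
Let $M$ be a closed connected smooth $n$-manifold, and let $n,k\ge3$. Then
$$\nu_k(M)\le\max\{kn+1,\ (k-1)(n+1)+2\}.$$
In particular, $\nu_k(M)\le kn+1$ for $n\ge k$.
\end{cor}
\begin{proof}
Let $N$ be this maximum. We take $M$ to be semialgebraic and verify (ii) of Theorem~\ref{thm}. Put
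$$T=\{\ell\in Z^\varepsilon\mid\ell(1)=0\},\qquad T'=T\cap W_{k-1}.$$
It suffices to find an odd map $T\to S^{N-2}$. Such a map extends to an odd map $Z^\varepsilon\to\R^{N-1}$, and we append $\ell(1)$ as the last coordinate.

By obstruction theory it is enough to show that $H^j(T/\pm1;A)=0$ for $j\ge N-1$ and every $\Z/2$-module $A$. Since $\dim T'\le(k-1)n+k-3<N-1$, this will follow from
\begin{equation}\label{van}
H^j_c\big((T\setminus T')/\pm1;A\big)=0\qquad\text{for }j\ge kn.
\end{equation}

Let $E$ be the preimage of $T\setminus T'$ under~\eqref{param}. It is a regular covering of $(T\setminus T')/\pm1$ with group $\pi=\mathfrak S_k\times\Z/2$. It splits according to the signs of $c_1,\dots,c_k$, and both signs occur in each part.

Fix the signs. Let $\Gamma$ join the indices of opposite signs, and let $\Lambda$ join distinct indices of equal signs. The graph $\Gamma$ is connected. The corresponding part of $E$ is homeomorphic to $(F^\varepsilon_\Gamma\setminus\Delta_\Lambda)\times\R^{k-2}$, where $F_\Gamma^\varepsilon$ is the compact set on which $|x_i-x_j|\ge\varepsilon$ for all edges $ij$ of $\Gamma$. For small $\varepsilon$, Hardt's theorem gives
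$$H_c^*(F_\Gamma^\varepsilon\setminus\Delta_\Lambda)=H^*(F_\Gamma^\varepsilon,F_\Gamma^\varepsilon\cap\Delta_\Lambda)\cong H^*(F_\Gamma,\Delta_\Lambda).$$
By Proposition~\ref{graph}, $H^j_c(E)$ vanishes with any constant coefficients for
$$j>(n-1)k+1+(k-2)=kn-1.$$

Let $j$ be the largest degree in which $H^j_c(E/\pi;A)\ne0$ for some $\pi$-module $A$. By the maximality of $j$, the surjection $\Z[\pi]\otimes A\to A$ induces a surjection $H_c^j(E;A)\to H^j_c(E/\pi;A)$. Hence $j\le kn-1$, which proves~\eqref{van}.
\end{proof}

\begin{cor}\label{sharp}
Let $k\ge4$ be even and let $n\ge k$ be a power of two. If $M$ is the connected sum of $k/2$ copies of $\RP^n$, then $\nu_k(M)=kn+1$.
\end{cor}
\begin{proof}
By Corollary~\ref{whitney} and Proposition~\ref{ch}, it suffices to find a mod 2 cycle of dimension $(n-1)k+1$ in $B_k(M)$ on which $\bar w$ is nonzero.

Write $M=U\cup U'$, where $U'=\RP^n\setminus\operatorname{Int}D$ for a small round disk $D$, and $U\cap U'=\partial D$. Let $H\subset\operatorname{Int}U'$ be the hyperplane orthogonal to the center of $D$. The cycles (1) of Subsection 2.5 in the other $k/2-1$ summands have a product $z$ in $B_{k-2}(\operatorname{Int}U)$. It is represented by a closed manifold of dimension $(n-1)(k-2)$, and $\bar w[z]=1$.

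A pair in the cycle $C$ has at most one point in $D$, and the other point is then close to $H$. So $C$ is homologous to $c_0+D\times H$, where $c_0$ is a chain in $B_2(U')$ with boundary $\partial D\times H$.

Next, $\partial D\times z$ bounds a chain $b$ in $B_{k-1}(U)$. To see this, let one more point range over $U$ minus small balls around the points of a configuration in $z$. The boundary of this chain consists of $\partial D\times z$ and a sphere bundle, in which the new point runs around one of the old ones. We move these two points to opposite ends of a diameter of the ball. The map of the sphere bundle then factors through its projectivization, so it is null-homologous mod 2.

Thus $c=c_0\times z+H\times b$ is a cycle in $B_k(M)$ of dimension $(n-1)k+1$. In $B_k(M\cup_{\partial D}D)$ it is a sum of two cycles:
$$c=(c_0+D\times H)\times z+H\times(b+D\times z).$$
On the first one $\bar w$ takes the value $\bar w[C]\,\bar w[z]=1$. On the second one it vanishes, because $\xi_1$ is trivial and $\dim H>0$. Hence $\bar w[c]=1$.
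\end{proof}

\begin{rmk}
In the proof of Theorem~\ref{thm}, the assumption $k\ge3$ enters only through the inequality $2k-2>k$ in Lemma~\ref{sparse}. For $k=2$ and $2N>3n+4$, condition (b) makes the supports of the elements of $\Sigma$ pairwise disjoint, and the rest of the proof is unchanged. With $m=N-1$ this is the Haefliger--Weber range $2m\ge3n+3$.
\end{rmk}

\begin{rmk}
For $k=3$ the smaller value in Corollary~\ref{odd} is the true maximum, since $P$ embeds in the round sphere $S^{2n+1}$ and no three points of a round sphere are collinear. For odd $k\ge5$ we have not decided between the two values. We also do not know whether $\nu_k(M)\le kn+1$ holds for all closed connected $M$ when $2\le n<k$.
\end{rmk}

\end{document}
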